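\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The cone of very free rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a smooth projective separably rationally connected variety in any characteristic. We determine the closed cone spanned by the very free rational curves on $X$. It consists of the nef curve classes on which every quotient of $T_X$ has nonnegative degree. It follows that very free rational curves detect pseudoeffectivity if $X$ is $F$-split or, in characteristic zero, if $X$ is log Calabi--Yau or $-K_X$ is nef. The main step shows that if a vector bundle and $T_X$ are both ample on a curve of any genus, then they are both ample on a rational curve. We also decide when the smooth locus of one of Koll\'ar's inseparable covers of $X$ contains a very free rational curve.
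\end{abstract}
\maketitle

\section{Introduction and statement of results}

Very free rational curves are the main tool for studying rationally connected varieties, and the first invariant of such a curve is its numerical class. Very free curves have been constructed on general Fano complete intersections in projective spaces and flag varieties, often with sharp control of the degree \cite{CZ14,CR19,CS21}. In this paper, we describe the classes of very free rational curves on every smooth projective variety that contains one. The ground field $k$ is algebraically closed, of any characteristic.

A morphism $\phi:\PP^1\to X$ to a smooth variety is \emph{very free} if $\phi^*T_X$ is ample. A smooth projective variety of positive dimension admits such a morphism exactly when it is \emph{separably rationally connected} (\emph{SRC}) \cite[IV.3.7]{Kol96}. In characteristic zero, this is the same as being rationally connected. A class $\alpha\in N_1(X)_{\mathbb R}$ is \emph{nef} if it is nonnegative on all effective divisors, and these classes form the cone $\Nef_1(X)$. For a nef class $\alpha$ and a torsion-free sheaf $E$, set
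\[
\mu^{\min}_\alpha(E)=\inf_Q\frac{c_1(Q)\cdot\alpha}{\rk Q},
\]
where $Q$ runs over the nonzero torsion-free quotients of $E$. A very free curve can be moved out of any divisor and away from any subset of codimension two \cite[II.3.7]{Kol96}. Its class therefore lies in the closed convex cone
\[
P(X)=\{\alpha\in\Nef_1(X)\mid \mu^{\min}_\alpha(T_X)\geq0\}.
\]
This cone can be smaller than $\Nef_1(X)$, since the quotient $Q=T_X$ already imposes $K_X\cdot\alpha\leq 0$.

For a smooth Fano variety in characteristic zero, Jovinelly, Lehmann and Riedl recently proved that every rational ray in the interior of $\Nef_1(X)$ contains a very free rational curve \cite[Theorem 1.5]{JLR26a}. They break a curve of higher genus into a rational curve and a remainder. Ampleness of $-K_X$ bounds the remainder, and generic smoothness makes the rational curve free. Neither is available in general. We show that the inequalities defining $P(X)$ are nevertheless the only constraints.

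\begin{theorem}\label{cone}
Let $X$ be a smooth projective SRC variety.
\begin{enumerate}
\item The closed cone spanned by the classes of very free rational curves on $X$ is $P(X)$.
\item Let $K$ be a closed convex cone such that $K\setminus\{0\}$ lies in the interior of $P(X)$. Then all but finitely many classes in $K$ of $1$-cycles with integer coefficients are classes of very free rational curves.
\end{enumerate}
\end{theorem}

Pseudoeffective divisors are characterized by their degrees on movable curves \cite{BDPP13}. For the following varieties, rational curves suffice.

\begin{theorem}\label{duality}
Let $X$ be a smooth projective SRC variety. Assume one of the following.
\begin{enumerate}
\item The characteristic is zero, and there is a log canonical pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef.
\item The characteristic is positive, and $X$ is globally $F$-split.
\end{enumerate}
Then Theorem \ref{cone} holds with $P(X)=\Nef_1(X)$. In particular, a divisor on $X$ is pseudoeffective if and only if it has nonnegative degree on every very free rational curve.
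\end{theorem}

\begin{example}
In characteristic zero, let $\Gamma\subset\PP^3$ be any smooth complete intersection of a smooth quartic with a surface of degree $m\geq5$. Let $X$ be the blowup of $\Gamma$, with exceptional divisor $\Theta$. The strict transform of the quartic is a smooth anticanonical divisor. It is contracted to a point by $|mH-\Theta|$, so $X$ is not Fano and its pseudoeffective cone is spanned by $\Theta$ and $4H-\Theta$. Fix $\eta>0$. By Theorem \ref{duality}, for all large $d$ and all integers $j$ with $\eta d\leq j\leq(4-\eta)d$, there is a very free rational curve on $X$ with $H$-degree $d$ and $\Theta$-degree $j$.
\end{example}

Theorems \ref{cone} and \ref{duality} come from the rank one case of a statement about vector bundles, which is the technical heart of the paper. We say that a bundle is \emph{ample on a curve} if its pullback under some morphism from a smooth connected projective curve is ample.

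\begin{theorem}\label{main}
Let $E$ be a vector bundle on a smooth projective SRC variety $X$. The following are equivalent.
\begin{enumerate}
\item There is a very free rational curve $\phi:\PP^1\to X$ with $\phi^*E$ ample.
\item The bundle $T_X\oplus E$ is ample on a curve.
\item There is a class $\alpha\in P(X)$ with $\mu^{\min}_\alpha(E)>0$.
\end{enumerate}
\end{theorem}

The essential implication is $(2)\Rightarrow(1)$. Following Mori, we prove it in characteristic $p$ and then lift. We degenerate the given curve to a union $S_0$ of rational curves, and we choose a very free rational curve with a germ that lifts to the degenerating family and meets $S_0$. We regard the intersections with $S_0$ as chips. At each chip we attach a cover of a component of $S_0$ and smooth the result. This moves the chips to neighboring components without changing their number, as in chip-firing on the dual graph \cite{BN07}. The curve stays rational however often the chips travel around the loops of that graph. Each round adds positivity, while the negativity caused by $S_0$ is bounded by a constant times the number of chips. Frobenius lets us subdivide the chips, so the process never stalls.

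The closest precedents for a single round are the smoothing of combs \cite[II.7]{Kol96} and Xu's removal of intersections with an exceptional divisor by attaching curves inside it \cite{Xu26}. The use of Frobenius to make curves of higher genus free appears in \cite{Gou16,JLR25}.

\begin{remark}
In characteristic zero, condition (2) already implies that $X$ is SRC \cite{BM16}. Gounelas raised the corresponding problem in characteristic $p$ \cite{Gou16}, where even a smooth Fano variety need not be SRC \cite{WW26}. We do not solve that problem in general, because our construction needs one very free rational curve to start from.
\end{remark}

In Section \ref{covers}, we do solve it for the inseparable covers that Koll\'ar used to prove nonrationality \cite{Kol95}. In characteristic $p$, a section $s$ of $L^p$ has a differential $ds:T_X\to L^p$ and defines a cover $y^p=s$ of $X$.

\begin{theorem}\label{cyclic}
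Let $X$ be a smooth projective SRC variety of dimension at least two in characteristic $p>0$. Let $L$ be a big line bundle, and let $s\in H^0(X,L^p)$ be such that the zero scheme of $ds$ is smooth of codimension at least two. Set $\cF=\ker(ds)$, and let $Y$ be the smooth locus of the cover $y^p=s$. The following are equivalent.
\begin{enumerate}
\item $Y$ contains a very free rational curve.
\item $T_Y$ is ample on a curve.
\item $\mu^{\min}_\alpha(\cF)>0$ for some $\alpha\in\Nef_1(X)$.
\end{enumerate}
\end{theorem}

Koll\'ar's obstruction is the positivity of $-c_1(\cF)=K_X+pL$. Theorem \ref{cyclic} says that it becomes a complete obstruction once all quotients of $\cF$ are taken into account.

\subsection*{Organization of the paper}
Section \ref{genus} contains the proof of Theorem \ref{main}. In Section \ref{applications}, we deduce Theorems \ref{cone} and \ref{duality}. Section \ref{covers} treats Theorem \ref{cyclic}.

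\section{Curves of higher genus in SRC varieties}\label{genus}

\subsection{Lowering the genus}
Most of the work in Theorem \ref{main} goes into the following case.

\begin{theorem}\label{reduction}
Let $E$ be a vector bundle on a smooth projective SRC variety $X$ in characteristic $p>0$. If $T_X\oplus E$ is ample on a curve of genus $g\geq1$, then it is ample on a rational curve.
\end{theorem}

We keep these hypotheses throughout the subsection. The conclusion asserts that an open subscheme of $\Mor(\PP^1,X)$ is nonempty, so we may enlarge $k$ at any time. We write $F$ for the absolute Frobenius. For a vector bundle $V$ on $\PP^1$, let $\mu(V)$ be the least degree of a summand. We will use the following consequence of \cite[Proposition 7.3]{Har66}. If $V$ is an ample bundle on a smooth projective curve and $A$ is a line bundle, then $F^{e*}V\otimes A^{-1}$ is globally generated and has no $H^1$ for $e\gg0$.

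We begin by constructing the degenerating family.

\begin{lemma}\label{family}
There exist
\begin{itemize}
\item a smooth affine curve $D$ with a function $t$ whose divisor is one reduced point $0$;
\item a smooth surface $S$, projective and flat over $D$, whose fiber $S_0$ has smooth rational curves as its reduced components;
\item an affine variety $B$, smooth over $D$, with $B_0\neq\emptyset$;
\item a morphism $G:\cC=S\times_DB\to X$;
\item an ample line bundle $A$ on $S$ and positive integers $e$, $r$, $N$
\end{itemize}
with the following properties.
\begin{enumerate}
\item The cokernel of $dG:T_{\cC/S}\to G^*T_X$ is killed by $t^N$.
\item For $W=F^{e*}T_X$ and for $W=F^{e*}E$, there is a map $u_W:A^{\oplus r}\to G^*W$ on $\cC$ whose cokernel is killed by $t^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a map $f$ from a smooth curve \emph{good} if $f^*(T_X\oplus E)$ is ample and $f^*T_X$ is globally generated with no $H^1$. This is an open condition. Composing the given curve with a high power of the $k$-linear Frobenius gives a good map of genus $g$. Good maps deform with their source, so a general member of the irreducible stack $\overline{\mathcal M}_{g,1}$ admits one.

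Choose a one-parameter family of stable pointed curves whose general member admits a good map and whose special member has only rational components. After a finite base change, a good map is defined on the generic fiber. We resolve the singularities of the total space, the indeterminacy of the map, and the nodes of the components. This adds only smooth rational curves. After shrinking the base, we obtain $D$, $t$, $S$ and a morphism $f:S\to X$ that is good on the generic fiber. Fix $A$. Choose $e$ so that, on the generic fiber, both bundles $f^*W\otimes A^{-1}$ are globally generated with no $H^1$.

We construct $B$ by N\'eron's smoothening process \cite[Chapter 3]{BLR90}. The map $f$ is a section of $M=\Mor_D(S,X\times D)$, and $M\to D$ is smooth at the generic point of this section. Shrink $D$, and embed an affine neighborhood of the section as a closed subscheme of an affine space over $D$, with the section as origin. We can split the coordinates as $(x,y)$ and choose equations $h$, as many as there are coordinates $y$, that cut out $M$ near that generic point and have $\partial h/\partial y$ invertible there. Multiplying by the adjugate of this matrix along the section and shrinking $D$, we may assume
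\[
h=t^ay+(\text{terms linear in }x)+(\text{terms of order at least two}).
\]
Substitute $x=t^{2a+2}x'$ and $y=t^{a+1}y'$, and divide by $t^{2a+1}$. The new equations reduce to $y'=0$ modulo $t$, so they define a scheme that is smooth over $D$ along $t=0$. Let $B$ be the component of its $D$-smooth locus through the origin of that fiber. It is integral and agrees with $M$ near the generic point of the section. Hence $B$ maps to $M$, which defines $G$.

There is a dense open set $B^\circ\subset B$ on which $B\to M$ is an open immersion, the maps $G_b$ are good, and the bundles $G_b^*W\otimes A^{-1}$ are globally generated with no $H^1$. A component of $B\setminus B^\circ$ that is not contained in $B_0$ cannot contain a component of the divisor $B_0$. We may therefore replace $B$ by an affine open set meeting $B_0$ such that $B\setminus B_0\subset B^\circ$.

For $b\notin B_0$, we have $T_{B/D,b}=H^0(G_b^*T_X)$. Thus $dG$ is surjective where $t\neq0$. By cohomology and base change, $G^*W\otimes A^{-1}$ is globally generated over the affine variety $B\setminus B_0$. Finitely many generators extend to $\cC$ after multiplication by a power of $t$, and they define $u_W$. The three cokernels are supported on $t=0$, so some $t^N$ kills them.
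\end{proof}

Fix the data of Lemma \ref{family}. From now on in this subsection, $W$ denotes either $F^{e*}T_X$ or $F^{e*}E$.

\begin{definition}
A \emph{curve with chips} is a morphism $\phi:\PP^1\to X$, together with a nonempty finite set of points $z_i\in\PP^1$ and lifts
\[
\gamma_i:\Spec\widehat\OO_{\PP^1,z_i}\to\cC,\qquad G\circ\gamma_i=\phi,
\]
such that each $c_i=\ord(\gamma_i^*t)$ is positive and finite. Its \emph{number of chips} is $c=\sum c_i$. We write $W_\phi\subset\phi^*W$ for the subsheaf that equals $\phi^*W$ away from the $z_i$ and whose completion at $z_i$ is the image of $\gamma_i^*u_W$.
\end{definition}

By Lemma \ref{family}, $W_\phi$ contains $\phi^*W(-N\sum c_iz_i)$. Hence
\begin{equation}\label{sandwich}
\mu(\phi^*W)-Nc\leq\mu(W_\phi)\leq\mu(\phi^*W).
\end{equation}
The next lemma is the only step in the proof of Theorem \ref{reduction} that uses the SRC hypothesis.

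\begin{lemma}\label{start}
There is a curve with chips such that $\mu(\phi^*T_X)\geq 2Nc$.
\end{lemma}

\begin{proof}
Choose an arc $\gamma:\Spec k[[w]]\to\cC$ with $c=\ord(\gamma^*t)$ positive and finite, and set $\ell=2Nc+1$. By \cite[IV.3.9]{Kol96}, there is a very free curve $\phi_0$ with $\phi_0(0)=G(\gamma(0))$.

Consider the open subscheme of $\Mor(\PP^1,X)$ where $\mu(\phi^*T_X)\geq\ell$. There $H^1(\phi^*T_X(-\ell))=0$, so restriction to $\Spec k[w]/(w^\ell)$ is a smooth morphism to the jet scheme of $X$. Its image is open and contains the constant jet at $G(\gamma(0))$, which is the jet of $\phi_0(w^\ell)$. It therefore contains the jet of $G(\gamma(\lambda w))$ for some $\lambda\neq0$. After rescaling $\gamma$, we have a map $\phi$ with $\mu(\phi^*T_X)\geq\ell$ and $\phi\equiv G\circ\gamma\pmod{w^\ell}$.

We correct $\gamma$ by Newton's method, keeping its projection to $S$ fixed. Suppose the congruence holds modulo $w^j$ with $j>2Nc$. The morphism $\cC\to S$ is smooth, and $w^{Nc}$ kills the cokernel of $\gamma^*dG$. Hence a change of $\gamma$ of order at least $j-Nc$ makes the congruence hold modulo $w^{2(j-Nc)}$, and $2(j-Nc)>j$. These corrections converge to a lift of $\phi$ with the same $c$.
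\end{proof}

We next describe the local move. Let $\Delta=\Spec k[[w,\ep]]$, and let $\widetilde\Delta$ be its blowup at the closed point, with exceptional curve $\Theta$. We identify the strict transform of $\{\ep=0\}$ with $\Spec k[[w]]$.

\begin{lemma}\label{local}
Let $\Gamma\subset S$ be a smooth proper rational curve with $\Gamma^2=-s\leq0$. Let $\sigma:\Spec k[[w]]\to S$ be an arc centered on $\Gamma$, and let $m\geq1$ satisfy $\ord(\sigma^*\Gamma)\geq sm$. Then $\sigma$ extends to a morphism $\widetilde\sigma:\widetilde\Delta\to S$ that maps $\Theta$ onto $\Gamma$ with degree $m$.
\end{lemma}

\begin{proof}
Since $H^1(T_\Gamma(js))=0$ for $j\geq1$, the formal neighborhood of $\Gamma$ retracts onto $\Gamma$. Since $H^1(\OO_\Gamma(js))=0$, the bundle $\OO(\Gamma)$ on this neighborhood is the pullback of $\OO_\Gamma(-s)$. The tautological section of $\OO(\Gamma)$ then identifies the neighborhood with the formal neighborhood of the zero section in the total space of $\OO_\Gamma(-s)$.

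This total space has charts $(z,u)$ and $(z^{-1},z^su)$. We may write $\sigma=(z(w),u(w))$ with $z(0)=0$ and $\ord u\geq\max(1,sm)$. Consider the rational map
\[
\big(z(w)+(\ep/w)^m,\ u(w)\big).
\]
It is regular where $\ep/w$ is regular, and it restricts to $\sigma$ on $\ep/w=0$. At the remaining point of $\Theta$, put $v=w/\ep$. The coordinates in the second chart are
\[
\frac{v^m}{1+v^mz(\ep v)}\qquad\text{and}\qquad \big(1+v^mz(\ep v)\big)^s\,\frac{u(\ep v)}{v^{sm}}.
\]
Both are regular, and the second is divisible by $\ep$. So the map is regular along $\Theta$ and sends it onto the zero section with degree $m$. Completing along $\Theta$ gives a formal morphism to $S$. It is algebraic by Grothendieck's existence theorem \cite[5.4.1]{EGA3}, because $\widetilde\Delta$ is proper over $\Delta$.
\end{proof}

\begin{proposition}\label{firing}
There is a constant $\delta>0$, depending only on $S$, with the following property. Let $\phi$ be a curve with $c$ chips such that $\mu(\phi^*T_X)\geq Nc$. Then, over an algebraically closed extension of $k$, there is a curve $\phi'$ with $c'$ chips such that, for both choices of $W$,
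\[
\frac{\mu(W_{\phi'})}{c'}\geq\frac{\mu(W_\phi)}{c}+\delta.
\]
\end{proposition}

\begin{proof}
Let $a_1$ be the sum of the multiplicities of the components of $S_0$. Let $a_2\geq1$ be an integer such that $-a_2\leq\Gamma^2\leq0$ for every component $\Gamma$. Set $a=a_1a_2$ and $\delta=1/(2a)$.

Precomposing with the $k$-linear Frobenius of $\PP^1$ multiplies $\mu(\phi^*T_X)$, $\mu(W_\phi)$ and every $c_i$ by $p$. We may thus assume $c_i\geq a$ for all $i$. Set $m_i=\lfloor c_i/a\rfloor$, so that $\sum m_i\geq\delta c$. We will construct $\phi'$ with $c'=c$ and $\mu(W_{\phi'})\geq\mu(W_\phi)+\sum m_i$.

\smallskip\noindent\emph{Step 1: the local deformations.}
Choose an affine coordinate $w$ at each $z_i$, and write $\gamma_i=(\sigma_i,\beta_{i,0})$ for the two projections to $S$ and $B$. Some component $\Gamma_i$ of $S_0$ satisfies
\[
\ord(\sigma_i^*\Gamma_i)\geq c_i/a_1\geq a_2m_i.
\]
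Lemma \ref{local} gives $\widetilde\sigma_i:\widetilde\Delta_i\to S$ mapping $\Theta_i$ onto $\Gamma_i$ with degree $m_i$. Since $D$ is affine, the composite $\widetilde\Delta_i\to D$ factors through $\Delta_i$. Hence every $D$-morphism $\beta_i:\Delta_i\to B$ extending $\beta_{i,0}$ gives an extension $\widetilde\gamma_i=(\widetilde\sigma_i,\beta_i):\widetilde\Delta_i\to\cC$ of $\gamma_i$.

\smallskip\noindent\emph{Step 2: the global deformation.}
Let $\Sigma$ be the blowup of $\PP^1\times\Spec k[[\ep]]$ at the points $(z_i,0)$. Its special fiber $\Sigma_0$ is a comb with handle $\PP^1$ and teeth $\Theta_i$, and there are flat maps $\widetilde\Delta_i\to\Sigma$. We claim that, for suitable $\beta_i$, there is a morphism $\psi:\Sigma\to X$ that equals $\phi$ on the handle and $G\circ\widetilde\gamma_i$ on $\widetilde\Delta_i$.

Let $U=\PP^1\setminus\{z_i\}$. By induction on $j$, we construct morphisms
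\[
\phi_j:U\times\Spec k[\ep]/(\ep^{j+1})\to X,\qquad
\beta_{i,j}:\Spec k[[w,\ep]]/(\ep^{j+1})\to B,
\]
the latter over $D$, such that $\phi_j$ and $G\circ(\widetilde\sigma_i,\beta_{i,j})$ agree on $\Spec k((w))[\ep]/(\ep^{j+1})$. For $j=0$ they are given.

The morphisms of level $j-1$ extend separately to level $j$, because their sources are affine and $X$ and $B\to D$ are smooth. The failure of the extensions to agree is an element of $\bigoplus_i\phi^*T_X\otimes k((w))$. Let $V\subset\phi^*T_X$ equal $\phi^*T_X$ on $U$ and have the image of $\gamma_i^*dG$ as its completion $\widehat V_i$ at $z_i$. Changing the extensions changes the failure by an arbitrary element of $H^0(U,V)+\bigoplus_i\widehat V_i$. The obstruction therefore lies in $H^1(\PP^1,V)$. By Lemma \ref{family}, $V$ contains $\phi^*T_X(-N\sum c_iz_i)$, so $\mu(V)\geq0$ and this group vanishes. This completes the induction, and we set $\beta_i=\lim_j\beta_{i,j}$.

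Embed $X$ in a projective space. Modulo $\ep^{j+1}$, the line bundles and sections that define our maps over $U$ and over the $\Spec\widehat\OO_{\PP^1,z_i}$ can be patched by formal gluing \cite{MB96}. We obtain compatible morphisms to $X$ from all the thickenings of $\Sigma_0$. They algebraize to $\psi$ by \cite[5.4.1]{EGA3}. On $\widetilde\Delta_i$, the maps $\psi$ and $G\circ\widetilde\gamma_i$ agree modulo every power of $\ep$, so they are equal.

\smallskip\noindent\emph{Step 3: the new chips.}
Let $k'$ be an algebraic closure of $k((\ep))$, and let $\phi':\PP^1_{k'}\to X_{k'}$ be the geometric generic fiber of $\psi$. The function $\tau_i=\widetilde\gamma_i^*t$ lies in $k[[w,\ep]]$, and $\tau_i(w,0)$ has order $c_i$. By Weierstrass preparation, $\tau_i$ is a unit times a distinguished polynomial of degree $c_i$ in $w$. Each root $\zeta\in k'$ has positive valuation, so the substitution $w=\zeta+w'$ defines a morphism
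\[
\Spec k'[[w']]\to\Delta_i\setminus\{0\}\subset\widetilde\Delta_i.
\]
Composing with $\widetilde\gamma_i$ lifts $\phi'$ at $\zeta$, and the order of $t$ on this lift is the multiplicity of $\zeta$. These lifts make $\phi'$ a curve with exactly $c$ chips.

\smallskip\noindent\emph{Step 4: the gain in positivity.}
The subscheme $\{\tau_i^N=0\}$ of $\Delta_i$ is finite over $k[[\ep]]$ and is a closed subscheme of $\PP^1\times\Spec k[[\ep]]$. Its preimage in $\widetilde\Delta_i$ is thus a closed subscheme of $\Sigma$. The cokernel $\mathcal Q_i$ of $\widetilde\gamma_i^*u_W$ is killed by $\tau_i^N$, so we may regard it as a quotient of $\psi^*W$ on $\Sigma$. Define
\[
\cW=\ker\Big(\psi^*W\to\bigoplus_i\mathcal Q_i\Big).
\]
This sheaf is torsion-free, hence flat over $k[[\ep]]$, and its geometric generic fiber is $W_{\phi'}$. Its pullback to $\widetilde\Delta_i$ is the image of $\widetilde\gamma_i^*u_W$. It follows that the restriction of $\cW$ to the handle, modulo torsion, is $W_\phi$. It also follows that $\cW|_{\Theta_i}$ is a quotient of a sum of line bundles of degree $m_i(A\cdot\Gamma_i)\geq m_i$.

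Let $\mathcal L$ be a line bundle on $\Sigma$ of degree $-\mu(W_\phi)-1$ on the handle and $-m_i$ on $\Theta_i$. We have a right exact sequence
\[
\bigoplus_i(\cW\otimes\mathcal L)|_{\Theta_i}(-1)\to(\cW\otimes\mathcal L)|_{\Sigma_0}\to(\cW\otimes\mathcal L)|_{\PP^1}\to0.
\]
The outer terms have no $H^1$. Since $H^1$ is right exact on a curve, the middle term has none either. By semicontinuity,
\[
H^1\Big(\PP^1_{k'},W_{\phi'}\big(-\mu(W_\phi)-1-\textstyle\sum m_i\big)\Big)=0.
\]
This says that $\mu(W_{\phi'})\geq\mu(W_\phi)+\sum m_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
For a curve with chips, let $\nu_T$ and $\nu_E$ be the ratios $\mu(W_\phi)/c$ for $W=F^{e*}T_X$ and $W=F^{e*}E$. By \eqref{sandwich}, the curve of Lemma \ref{start} has $\nu_T\geq2p^eN-N\geq p^eN$. Again by \eqref{sandwich}, every curve with $\nu_T\geq p^eN$ has $\mu(\phi^*T_X)\geq Nc$. So we may apply Proposition \ref{firing} any number of times, and each application raises both ratios by at least $\delta$. After finitely many steps, $\nu_E>0$. Then $\phi^*T_X$ and $\phi^*E$ are both ample by \eqref{sandwich}.
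\end{proof}

\subsection{Proof of Theorem \ref{main}}
To pass from a nef class to a curve, we need a restriction lemma. For a vector bundle $W$, set
\[
\overline\mu_\alpha(W)=\inf_{e\geq0}\ p^{-e}\mu^{\min}_\alpha(F^{e*}W).
\]
In characteristic zero, only $e=0$ is allowed, both here and below, and $p^e$ means $1$. The function $\overline\mu_\alpha(W)$ is superadditive in $\alpha$. It is at least $-H\cdot\alpha$ if $W(H)$ is globally generated. The volume estimate in the next proof adapts the orthogonality argument of \cite{BDPP13}, and the normalization of $\alpha$ comes from \cite{LX19}.

\begin{lemma}\label{restriction}
Let $W$ be a vector bundle on a smooth projective variety $X$ of dimension $n\geq2$. If $\overline\mu_\alpha(W)>0$ for some $\alpha$ in the interior of $\Nef_1(X)$, then $W$ is ample on a curve.
\end{lemma}

\begin{proof}
Fix an ample divisor $H$ with $W(H)$ globally generated. We omit pullbacks of divisors from the notation. Since $\alpha$ is interior, the ratio $\vol(D)/(D\cdot\alpha)^n$ is bounded on big divisors $D$. Rescale $\alpha$ so that its supremum is $1$.

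Fix a small $\tau>0$. By Fujita approximation \cite{Laz04,Tak07}, there are a big $\mathbb Q$-divisor $D$, a birational morphism $\pi:X'\to X$ from a normal projective variety, and an ample $\mathbb Q$-divisor $A$ on $X'$ such that
\[
D\cdot\alpha\leq1,\qquad D-A\text{ is effective},\qquad A^n\geq1-\tau^2.
\]
Let $M$ be a nef divisor on a normal projective birational model dominating $X'$, and suppose its pushforward $M_X$ to $X$ has $M_X\cdot\alpha>0$. Put $s=\tau/(M_X\cdot\alpha)$. Volume does not decrease under birational pushforward, so Siu's inequality \cite[2.2.15]{Laz04} gives
\[
1-\tau^2-ns\,A^{n-1}\cdot M\leq\vol(A-sM)\leq\vol(D-sM_X)\leq(1-\tau)^n.
\]
Similarly, with $s=\tau/(H\cdot\alpha)$,
\[
1-\tau^2+ns\,A^{n-1}\cdot H\leq(A+sH)^n\leq\vol(D+sH)\leq(1+\tau)^n.
\]
Hence, for a constant $\kappa$ depending only on $n$,
\begin{equation}\label{volume}
A^{n-1}\cdot M\geq(1-\kappa\tau)M_X\cdot\alpha,\qquad A^{n-1}\cdot H\leq(1+\kappa\tau)H\cdot\alpha.
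\end{equation}

Let $Q'$ be a torsion-free quotient of $\pi^*F^{e*}W$ of rank $r>0$. Its generic fiber determines a torsion-free quotient $Q$ of $F^{e*}W$ on $X$ and a locally free quotient $Q''$ on some higher model. The divisor $M=c_1(Q'')+rp^eH$ is base point free. Its pushforwards to $X'$ and $X$ are $c_1(Q')+rp^eH$ and $c_1(Q)+rp^eH$. By \eqref{volume},
\[
\frac{c_1(Q')\cdot A^{n-1}}{rp^e}\geq(1-\kappa\tau)\big(\overline\mu_\alpha(W)+H\cdot\alpha\big)-(1+\kappa\tau)H\cdot\alpha.
\]
The right side is independent of $e$ and $Q'$, and it is positive for small $\tau$. Thus $\overline\mu_{A^{n-1}}(\pi^*W)>0$.

Let $\rho:X''\to X'$ be a smooth projective alteration \cite{dJ96}, and let $W''$ be the pullback of $W$. Slopes with respect to $(\rho^*A)^{n-1}$ can be computed on the finite part of the Stein factorization of $\rho$. Finite pullback multiplies $\overline\mu$ by the degree. For separable maps this follows from Galois descent of the Harder--Narasimhan filtration, and purely inseparable maps are dominated by a power of Frobenius. So $W''$ has positive $\overline\mu$ with respect to $(\rho^*A)^{n-1}$. By superadditivity, this persists when we add a small ample $\mathbb Q$-divisor to $\rho^*A$, which makes it ample.

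For this polarization, the Harder--Narasimhan factors of some $F^{e*}W''$ are strongly semistable \cite[Theorem 2.7]{Lan04}, and their slopes are positive. They remain strongly semistable on the geometric generic complete intersection curve of suitably large degrees \cite{Lan10}. In characteristic zero, we use semistability and \cite{MR82} instead. The restricted factors are ample, so $W''$ is ample on this curve. Since ampleness is open, it is also ample on a curve defined over $k$.
\end{proof}

We also need the following standard facts.

\begin{lemma}\label{semigroup}
On a smooth projective SRC variety, the classes of very free rational curves are closed under addition. They generate the group of numerical classes of $1$-cycles with integer coefficients.
\end{lemma}

\begin{proof}
Two very free curves can be deformed to meet, and their union then smooths to a very free curve. By \cite[Theorem 1.3]{TZ14}, rational curves generate the Chow group of $1$-cycles of a smooth projective SRC variety. If enough very free teeth are attached to a rational curve, then a subcomb containing the handle smooths to a very free curve \cite[II.7.9, II.7.10]{Kol96}. So the class of every rational curve is a difference of very free classes.
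\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\dim X\geq2$. For $(1)\Rightarrow(3)$, let $\alpha$ be the class of $\phi$. Given a torsion-free quotient $Q$ of $E$, a general deformation of $\phi$ lies in the locus where $Q$ is locally free, and $Q$ is ample on it. Hence $\mu^{\min}_\alpha(E)\geq1$.

For $(3)\Rightarrow(2)$, we first note that $\overline\mu_\alpha=\mu^{\min}_\alpha$ when $\alpha\in P(X)$. Indeed, by \cite[Lemma 2.7 and Theorem 3.3]{JLR26b}, if $c_1(T_X/\cF)\cdot\alpha\geq0$ for every $p$-closed foliation $\cF$, then every $\alpha$-semistable sheaf is strongly semistable. So $\overline\mu_\alpha(T_X)\geq0$ and $\overline\mu_\alpha(E)>0$. By Lemma \ref{semigroup}, finitely many very free classes span $N_1(X)_{\mathbb R}$. Their sum $\beta$ is interior to $\Nef_1(X)$, and $\overline\mu_\beta(T_X)\geq1$ by the argument of the previous paragraph. For small $\eta>0$, the class $\alpha+\eta\beta$ is interior, and superadditivity gives $\overline\mu_{\alpha+\eta\beta}(T_X\oplus E)>0$. Lemma \ref{restriction} now gives (2).

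In positive characteristic, $(2)\Rightarrow(1)$ is Theorem \ref{reduction}. In characteristic zero, spread out $X$, $E$, the given curve and one very free rational curve over a finitely generated ring $R\subset k$. After localizing $R$, the hypotheses hold on every geometric fiber. By the case of positive characteristic, the open subscheme of $\Mor_R(\PP^1,X)$ on which $T_X\oplus E$ pulls back to an ample bundle is nonempty. It is smooth over $R$, so it dominates $\Spec R$ and has a $k$-point.
\end{proof}

\section{Applications of Theorem \ref{main}}\label{applications}

In this section, we take $E$ to be a line bundle and obtain the description of the cone by duality.

\begin{proof}[Proof of Theorem \ref{cone}]
Let $V\subset P(X)$ be the closed cone spanned by very free rational curves, and suppose $\alpha\in P(X)\setminus V$. Some real divisor class is positive on $\alpha$ and nonpositive on $V$. After subtracting a small ample class, it is negative on $V\setminus\{0\}$ and still positive on $\alpha$. These conditions are open, so they hold for a line bundle $L$. Since $\mu^{\min}_\alpha(L)=L\cdot\alpha>0$, Theorem \ref{main} gives a very free rational curve on which $L$ is ample. This contradiction proves (1).

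For (2), we use the approximation theorem for semigroups \cite[Theorem 1.6]{KK12}. Suppose a semigroup generates a lattice, and a closed strictly convex cone lies, apart from the origin, in the interior of the cone that the semigroup spans. Then the semigroup contains all but finitely many lattice points of the smaller cone. By (1) and Lemma \ref{semigroup}, this applies to the semigroup of very free classes and the cone $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{duality}]
In both cases, every torsion-free quotient of $T_X$ has pseudoeffective first Chern class. This is \cite[Theorem 1.4]{Ou23} together with \cite{BDPP13} in case (1), and \cite[Theorem 1.8]{JLR26b} in case (2). Hence $P(X)=\Nef_1(X)$. The dual of $\Nef_1(X)$ is the pseudoeffective cone, so the last assertion follows from Theorem \ref{cone}.
\end{proof}

\begin{remark}
For an arbitrary smooth projective SRC variety, dualizing Theorem \ref{cone} describes the divisors that are nonnegative on all very free rational curves. They form the closed cone spanned by the effective divisors and the first Chern classes of the torsion-free quotients of $T_X$.
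\end{remark}

\section{Inseparable covers}\label{covers}

In this section, we apply Theorem \ref{main} to a bundle of higher rank. We use the notation of Theorem \ref{cyclic}, and we let $Z$ be the zero scheme of $ds$. The cover $y^p=s$ is a hypersurface in the total space of $L$, and the differential of its equation is $-ds$. Hence $Y$ is the preimage of $X\setminus Z$. Writing $\pi:Y\to X$ for the projection, we have an exact sequence
\begin{equation}\label{tangent}
0\to\pi^*L\to T_Y\to\pi^*\cF\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{cyclic}]
Clearly (1) implies (2). Assume (2). After composing with a power of Frobenius, the pullback of $T_Y$ is globally generated with no $H^1$. The deformations of the curve then dominate $Y$, and a general one avoids any given subset of codimension two \cite[II.3.7]{Kol96}. So the class $\alpha$ of its image in $X$ is nef. By \eqref{tangent}, every nonzero torsion-free quotient of $\cF$ has positive integer degree on $\alpha$. This gives (3).

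Now assume (3). Since $L$ is big and $\alpha\neq0$, we have $L\cdot\alpha>0$. Away from $Z$, the bundle $T_X$ is an extension of $L^p$ by $\cF$, so $\alpha\in P(X)$. Let $b:X'\to X$ be the blowup of $Z$, with exceptional divisor $\Theta$. It is smooth and SRC, and
\[
\cF'=\ker\big(b^*T_X\to b^*L^p(-\Theta)\big)
\]
is the kernel of a surjection of vector bundles. Define a nef class $\alpha'$ on $X'$ by $D\cdot\alpha'=b_*D\cdot\alpha$. Slopes with respect to $\alpha'$ depend only on the restriction of a sheaf to $X'\setminus\Theta$. Hence $\alpha'\in P(X')$ and $\mu^{\min}_{\alpha'}(\cF'(-\Theta))>0$.

By Theorem \ref{main}, there is a very free curve $\phi:\PP^1\to X'$ on which $\cF'(-\Theta)$ is ample. We may assume that it is not contained in $\Theta$. Setting $d=\deg\phi^*\Theta$, we have $\mu(\phi^*\cF')>d$.

The curve $b\circ\phi$ is very free on $X$, so it has a deformation $\Phi:\PP^1\times\Spec k[[\ep]]\to X$ whose generic fiber avoids $Z$. Let $\mathcal K$ be the kernel of $\Phi^*ds$. Both $\mathcal K$ and the image of $\Phi^*ds$ are flat over $k[[\ep]]$. The special fiber $\mathcal K_0$ is therefore a subsheaf of $\phi^*\cF'$ of full rank, and comparing degrees shows that its colength is $d$. Thus
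\[
\mu(\mathcal K_0)\geq\mu(\phi^*\cF')-d>0,
\]
and $\cF$ is ample on the generic fiber of $\Phi$.

By openness, there is a very free rational curve in $X\setminus Z$, defined over $k$, on which $\cF$ is ample. The big line bundle $L$ has positive degree on it. After composing with the $k$-linear Frobenius of $\PP^1$, the pullback of $s$ is a $p$-th power, so the curve lifts to $Y$. The lift is very free by \eqref{tangent}.
\end{proof}

\end{document}
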